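# Stable solutions are $C^{1,\delta}$ up to dimension six, and the critical dimension of the MEMS problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stable solutions of $-\Delta u=f(u)$, with $f$ nondecreasing, satisfy an interior $C^{1,\delta}$ estimate independent of $f$ in dimensions $n\le 6$. For $n\ge7$ even a Lipschitz estimate is false. As a consequence, for $n\le6$, stable and extremal solutions of the electrostatic MEMS problem never touch down, for every nondecreasing nonintegrable force law and in every bounded Lipschitz domain. This solves an open problem of Bruera and Cabré. In dimension $7$ the same conclusion holds for a class containing all nondecreasing laws with at least inverse-square growth.

## 1. Introduction

The deflection of a membrane in an electrostatic micro-electromechanical system (MEMS) is modelled by

$$-\Delta u=\lambda\,a(x)f(u),\quad 0\le u<1\ \text{ in }\Omega\subset\mathbb R^n,\qquad u=0\ \text{ on }\partial\Omega. \tag{$P_\lambda$}$$

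Here $a$ is the permittivity profile and the force law $f$ blows up at $1$. Stable solutions $u_\lambda$ exist for $\lambda$ below a pull-in voltage $\lambda^*$. The basic question is whether the extremal solution $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is classical or touches down, that is, reaches the value $1$.

### Previous results

For $f(t)=(1-t)^{-2}$, Ghoussoub and Guo [GG] proved that $u^*$ is classical when $n\le7$, and pointed out that the critical dimension depends on the force law. For $a\equiv1$ and pure powers, the critical dimensions go back to Joseph–Lundgren [JL] and Mignot–Puel [MP].

For general $f$ with $\int_0^1f=\infty$, the expected range is $n\le6$. After partial results in [CES, LYZ], Bruera and Cabré [BC] reached this range for nondecreasing $f$ satisfying the Crandall–Rabinowitz condition
$$\liminf_{t\uparrow1}\,ff''/(f')^2>1 .$$
Their global result also assumes that $f$ is convex and $\Omega$ is smooth. They posed as an open problem whether the Crandall–Rabinowitz condition can be removed; see also [C, §3.5]. The answer was known to be positive for radial solutions (Peng–Villegas [PV]) and for convex $f$ when $n\le2$ [BC, FF]. Figalli and Franceschini [FF] also bound the dimension of the touchdown set, under further asymptotic hypotheses on a convex $f$.

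Concerning estimates independent of $f$, Cabré, Figalli, Ros-Oton and Serra [CFRS] proved a Hölder estimate with a small exponent for $n\le9$ and $f\geq0$. Huang, Zhou and Zou [HZZ] removed the sign condition and obtained explicit exponents, all at most $1/2$, for $n\le 5$. Such estimates do not settle the touchdown problem, whose borderline profile is the Lipschitz cone $1-|x|$. Universal gradient bounds were known for radial solutions when $n\le6$ [V], and for convex $f$ in the plane, where [FF] gives a $C^{1,1}$ estimate.

### New results

Throughout, $f$ is a **nondecreasing** $C^1$ function on an interval, and $a>0$ is locally Lipschitz with $|\nabla\log a|\le\Lambda$. The results are new already for $a\equiv1$. A solution $u\in C^2(\Omega)$ of
$$-\Delta u=a(x)f(u) \tag{1.1}$$
is *stable* if $\int af'(u)\phi^2\le\int|\nabla\phi|^2$ for all $\phi\in C_c^\infty(\Omega)$.

**Theorem 1.** *There is an absolute constant $\delta>0$ such that every stable solution of (1.1) in $B_1\subset\mathbb R^n$ satisfies the following estimates, with $C=C(n,\Lambda)$.*

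*(a) If $n\le6$, then $\|u\|_{C^{1,\delta}(B_{1/2})}\le C\|u\|_{L^1(B_1)}$.*

*(b) If $n=7$, then $\|u\|_{C^{0,3/4}(B_{1/2})}\le C\|u\|_{L^1(B_1)}$.*

*(c) In every dimension, $\|u\|_{W^{2,2}(B_{1/2})}\le C\|u\|_{L^1(B_1)}$.*

No sign, convexity or growth condition is imposed on $f$.

**Theorem 2.** *Let $f\in C^1([0,1))$ be nonnegative and nondecreasing, let $F(t)=\int_0^tf$, and let $\Lambda^{-1}\le a\le\Lambda$. Assume that either*
$$n\le6\ \text{ and }\ \int_0^1f=\infty,\qquad\text{or}\qquad n=7\ \text{ and }\ \limsup_{t\uparrow1}\,(1-t)^{5/3}f(t)=\infty .$$

*(a) Every stable solution $0\le u<1$ of (1.1) in $B_1$ satisfies $u\le1-\eta$ in $B_{1/2}$, with $\eta=\eta(f,\Lambda)>0$. For $n\le6$, more precisely,*
$$\|F(u)\|_{L^\infty(B_{1/2})}\le C(\Lambda)\|u\|_{L^1(B_1)}^2 .$$

*(b) Let $\Omega$ be a bounded Lipschitz domain. Every stable solution $u\in C^2(\Omega)\cap C(\overline\Omega)$ of (1.1) with $0\le u<1$ and $u|_{\partial\Omega}=0$ satisfies $u\le1-\eta$ in $\Omega$, with $\eta=\eta(f,\Lambda,\Omega)>0$.*

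**Corollary 3.** *Let $n,f,a,\Omega$ be as in Theorem 2, with $f(0)>0$. Then the extremal solution of $(P_\lambda)$ is classical and $\max u^*<1$.*

The case $n\le6$ answers the question of Bruera and Cabré. The case $n=7$ shows that, for positive Lipschitz profiles, the range $n\le 7$ of [GG] holds for every nondecreasing $f\ge c(1-t)^{-2}$.

### Sharpness

*The dimensions in Corollary 3 are optimal.* In the unit ball with $a\equiv1$, the extremal solution is $1-|x|$ for $f=(1-t)^{-1}$ and $n\ge7$. It is $1-|x|^{2/3}$ for $f=(1-t)^{-2}$ and $n\ge8$. See [JL] and [BC, §1.2].

*There is no universal Lipschitz estimate for $n\ge7$.* In $\mathbb R^7$, let $s=19/20$, $\varrho=\varepsilon^2+|x|^2$ and $u_\varepsilon=-\varrho^{s/2}$. Then
$$-\Delta u_\varepsilon=s(5+s)\varrho^{s/2-1}+s(2-s)\varepsilon^2\varrho^{s/2-2}=f_\varepsilon(u_\varepsilon),$$
where $f_\varepsilon$ is positive, increasing and convex. Moreover
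$$f_\varepsilon'(u_\varepsilon)=(2-s)\Big(\frac{5+s}{\varrho}+\frac{(4-s)\varepsilon^2}{\varrho^2}\Big)\le\frac{(2-s)(5+s)}{|x|^2}<\frac{25}{4|x|^2}.$$
So $u_\varepsilon$ is stable by Hardy's inequality, while $u_\varepsilon\to-|x|^{19/20}$. For $n>7$, add dummy variables.

*Monotonicity is necessary in Theorem 1(a) and (c).* The functions $-\varepsilon\log(1+e^{x_1/\varepsilon})$ solve equations with $f_\varepsilon\geq0$. They are stable because their $x_1$-derivative has a strict sign, and they converge to $-x_1^+$.

We do not claim that the exponents $\delta$ and $3/4$ are optimal.

### The method

Take $a\equiv1$, and put $g=-\Delta u$ and $V=f'(u)$. Since $V\ge0$, stability has the dual form $\|V\psi\|^2_{\dot H^{-1}}\le\int V\psi^2$. We apply this to weighted versions of the test functions $|\nabla u|$ of [SZ] and $\partial_ru$ of [CC, CFRS]. Because $V\nabla u=\nabla g$, the nonlinearity disappears from both sides.

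We then prove that *every* compactly supported function satisfies the reverse inequality, with a gain (Proposition 6). This is done by a Mellin transform, in the spirit of Maz'ya's weighted inequalities for the bilaplacian [M]. In dimension $6$ the two test functions are combined so that the resulting matrix weight is divergence free. The inequality is then unchanged when an affine function is added, which allows us to pass the Lipschitz threshold.

A stable solution remains stable when dummy variables are added. We therefore assume $n\ge6$ in Sections 2–4.

## 2. Two inequalities in $\dot H^{-1}$

Let $\Gamma=c_n|x|^{2-n}$ be the fundamental solution of $-\Delta$, and let $2_*=2n/(n+2)$. For scalar or vector valued $b\in L^{2_*}(\mathbb R^n)$, set
$$\|b\|_*=\sup\Big\{\int b\cdot\phi:\ \phi\in C_c^\infty,\ \|\nabla\phi\|_2\le1\Big\}.$$
With the unitary Fourier transform,
$$\|b\|_*^2=\iint\Gamma(x-y)\,b(x)\cdot b(y)\,dx\,dy=\int\frac{|\hat b(\zeta)|^2}{|\zeta|^2}\,d\zeta\le C\|b\|_{2_*}^2 .$$
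We use three consequences:

- If $|b|\le b'$, then $\|b\|_*\le\|b'\|_*$.
- If $b$ is supported in a unit ball, then $\|b\|_*\le C\|b\|_2$.
- $\|\nabla\psi\|_*=\|\psi\|_2$.

The first lemma is the Birman–Schwinger form of stability.

**Lemma 4.** *Let $V\ge0$ be bounded and compactly supported, and suppose that*
$$\int V\phi^2\le(1+\varepsilon)\int|\nabla\phi|^2\qquad\text{for all }\phi\in C_c^\infty(\mathbb R^n). \tag{2.1}$$
*Then $\|V\psi\|_*^2\le(1+\varepsilon)\int V\psi^2$ for all $\psi\in L^2$.*

*Proof.* Combine (2.1) with $\int V\psi\phi\le(\int V\psi^2)^{1/2}(\int V\phi^2)^{1/2}$. ∎

The second lemma says that taking the modulus of a gradient field increases its norm by a definite factor. A similar reflection kernel appears in Hélein's proof of the isoperimetric inequality [H].

**Lemma 5.** *Let $b\in L^{2_*}(\mathbb R^n;\mathbb R^n)$, and let $\psi\in L^2$ with $\nabla\psi\in L^{2_*}$. Then*
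$$\|\psi\|_2\le\sqrt{\tfrac{n-2}{n}}\;\big\||b|\big\|_*+\|\nabla\psi-b\|_* .$$

*Proof.* The matrix kernel
$$T_{ij}(x)=\Gamma(x)\Big(\delta_{ij}-2\frac{x_ix_j}{|x|^2}\Big)=\frac{n-4}{n-2}\,\Gamma\delta_{ij}+\frac2{n-2}\,\partial_j(x_i\Gamma)$$
has operator norm $\Gamma(x)$. Convolution with $\partial_j(x_i\Gamma)$ has Fourier multiplier $2\zeta_i\zeta_j/|\zeta|^4$. Let $\mathbb P$ be the orthogonal projection onto gradient fields, whose multiplier is $\zeta\otimes\zeta/|\zeta|^2$. Then
$$\big\||b|\big\|_*^2\ge\iint b(x)\cdot T(x-y)b(y)=\frac{n-4}{n-2}\|b\|_*^2+\frac4{n-2}\|\mathbb Pb\|_*^2\ge\frac n{n-2}\|\mathbb Pb\|_*^2 .$$
Finally, $\|\psi\|_2=\|\mathbb P\nabla\psi\|_*\le\|\mathbb Pb\|_*+\|\nabla\psi-b\|_*$. ∎

## 3. A weighted inequality for arbitrary functions

Write $r=|x|$ and $\theta=x/r$. We consider two sets of parameters:

- **Case I:** $n=6$, $\alpha=1+\delta$ with $0<\delta\le\frac14$, and $k+1=5/(3-2\alpha)$.
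- **Case II:** $n=7$, $\alpha=3/4$, and $k=18/5$.

Put $\tau=\alpha+\frac{n-4}2$, so that $2\tau<n-1$. Define
$$S=r^{-2\tau}(\mathrm{Id}+k\,\theta\otimes\theta),\qquad E(b)^2=k\,\|r^{-\tau}b\cdot\theta\|_*^2+\big\|r^{-\tau}|b|\big\|_*^2 .$$
The functional $E$ satisfies the triangle inequality. For $b$ supported in $B_1$ we have $E(b)\le C\|r^{-\tau}b\|_2$.

**Proposition 6.** *There are $\delta,c,C>0$ such that the following holds in both cases. Let $w\in C_c^2(B_1)$ with $g=-\Delta w$ Lipschitz, and set*
$$N=\|r^{-\tau}g\|_2,\qquad I=\int\nabla g\cdot S\nabla w .$$
*Let $P=\nabla w(0)$ in Case I and $P=0$ in Case II. Then*
$$E(\nabla g)^2\ge I+cN^2, \tag{3.1}$$
$$|I|\le CN^2,\qquad \|r^{-\tau-1}(\nabla w-P)\|_2+\|r^{-\tau}\nabla w\|_2\le CN. \tag{3.2}$$

*Proof.* Since $r^{-2\tau}$ is locally integrable, mollification, dominated convergence and Fatou's lemma reduce the proof to smooth $w$.

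**Step 1: removing the affine part.** In Case I,
$$\operatorname{div}(SP)=\big(k(n-1-2\tau)-2\tau\big)\,r^{-2\tau-1}P\cdot\theta=0\qquad(x\ne0)$$
by the choice of $k$. As $2\tau<n-1$, it follows that $\int\nabla g\cdot SP=0$. So in both cases $I=\int\nabla g\cdot S\nabla\tilde w$, where $\tilde w=w-w(0)-P\cdot x$. The functions
$$W(s,\theta)=e^{-\alpha s}\tilde w(e^s\theta),\qquad G(s,\theta)=e^{(2-\alpha)s}g(e^s\theta)$$
decay exponentially, with all derivatives, at both ends of $\mathbb R\times\mathbb S^{n-1}$.

**Step 2: diagonalization.** Expand in a real orthonormal basis of spherical harmonics $Y$, with degree denoted by $\ell$, and take the Fourier transform in $s$. We say that a quadratic expression has *symbol* $\sigma(\ell,\xi)$ if it equals $\sum_Y\int\sigma\,|\widehat G_Y(\xi)|^2d\xi$. Thus $N^2$ has symbol $1$. Set
$$h=\tfrac{n-2}2,\quad \gamma=2-\alpha,\quad z=\alpha+i\xi,\quad p=z-2,\quad t=\xi^2,$$
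$$L=\ell+h,\quad \mu=\ell(\ell+2h),\quad K=L^2+t,\quad D=(\ell-z)(\ell+z+2h),$$
$$\Pi=\big((L-1)^2+t\big)\big((L+1)^2+t\big)=(K-1)^2+4t .$$

Since $-\Delta(r^zY)=D\,r^pY$, we have $\widehat G=D\widehat W$. Since $\alpha$ is positive and not an integer, $|D|\ge c(\alpha)K$. Hence $\|r^{-\tau-1}\nabla\tilde w\|_2^2$ has the bounded symbol $(|z|^2+\mu)/|D|^2$, and $I$ has the bounded symbol
$$\mathcal R=\operatorname{Re}\frac{(k+1)p\bar z+\mu}{\bar D}.$$
Outside $B_1$ we have $\nabla\tilde w=-P$, so also $|P|\le CN$. This proves (3.2).

In Case I with $\ell=1$, the numerator of $\mathcal R$ factors as $(k+1)(1-\bar z)(\bar z+3-2\alpha)$. Therefore
$$\mathcal R=(k+1)\operatorname{Re}\frac{z+3-2\alpha}{z+5}\qquad(n=6,\ \ell=1). \tag{3.3}$$
We use this formula also at $\alpha=1$.

Next we compute $\dot H^{-1}$ norms. If $\phi=r^{-h}\Phi(s,\theta)$ and $b=r^{-h-2}\Psi(s,\theta)$, then
$$\int b\phi\,dx=\int\Psi\Phi\,ds\,d\theta,\qquad \int|\nabla\phi|^2dx=\int\big(\Phi_s^2+|\nabla_\theta\Phi|^2+h^2\Phi^2\big)\,ds\,d\theta .$$
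Hence $\|b\|_*^2=\sum_Y\int K^{-1}|\widehat\Psi_Y|^2d\xi$. In particular, $\|r^{-\tau}g_r\|_*^2$ has symbol $|p|^2/K$.

For vector fields we use
$$Y^-=\ell Y\theta+\nabla_\theta Y,\qquad Y^+=-(\ell+2h)Y\theta+\nabla_\theta Y .$$
These are the restrictions to the sphere of $\nabla(r^\ell Y)$ and $\nabla(r^{-\ell-2h}Y)$. Their Cartesian components are therefore spherical harmonics of degrees $\ell-1$ and $\ell+1$, respectively. All these fields are mutually orthogonal, and their squared norms are $2L\ell$ and $2L(\ell+2h)$.

The reflected gradient $\nabla g-2g_r\theta$ corresponds to $-pY\theta+\nabla_\theta Y$. Projecting onto $Y^\pm$, we find that $\|r^{-\tau}(\nabla g-2g_r\theta)\|_*^2$ has symbol
$$\mathcal N=\frac1{2L}\left[\frac{\ell\,|\ell+2h-p|^2}{(L-1)^2+t}+\frac{(\ell+2h)\,|\ell+p|^2}{(L+1)^2+t}\right]=\frac{|p|^2(K+1-2h)+\mu(K+1+2h+4\gamma)}{\Pi}.$$
In the same way, $\|r^{-\tau-1}g\theta\|_*^2$ has symbol at most $1/((L-1)^2+t)\le4/K$.

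**Step 3: two lower bounds.** The reflected gradient has modulus $|\nabla g|$. So $E(\nabla g)^2-I$ is bounded below by the form with symbol
$$\mathcal M=\frac{k|p|^2}{K}-\mathcal R+\mathcal N .$$
Now apply Lemma 5 with $\psi=r^{-\tau}g$ and $b=r^{-\tau}\nabla g$. Since $n/(n-2)>5/4$, it gives
$$\big\|r^{-\tau}|\nabla g|\big\|_*^2\ge\tfrac54N^2-C\|r^{-\tau-1}g\theta\|_*^2 .$$
So $E(\nabla g)^2-I$ is also bounded below by the form with symbol
$$\mathcal M'=\frac{k|p|^2}{K}-\mathcal R+\frac54-\frac{C_0}{K},$$
where $C_0$ does not depend on $\delta$.

**Step 4: conclusion.** First take $(n,\alpha,k)=(6,1,4)$ or $(7,\frac34,\frac{18}5)$. Lemma 7 below shows that $\mathcal M>0$ everywhere. As $K\to\infty$ we have $\mathcal R=1+kt/K+o(1)$, and thus $\mathcal M'\to\frac14$. Choose $K_0$ such that $\mathcal M'\ge\frac18$ for $K\ge K_0$. On the compact set $\{K\le K_0\}$, the symbol $\mathcal M$ has a positive minimum and $\mathcal M'$ is bounded. Hence, for a small $\omega\in(0,1)$,
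$$\inf_{\ell,\xi}\big[(1-\omega)\mathcal M+\omega\mathcal M'\big]>0. \tag{3.4}$$
This proves (3.1) in Case II.

In Case I, the symbols $\mathcal M$ and $\mathcal M'$ are Lipschitz in $\alpha\in[1,\frac54]$, uniformly in $(\ell,\xi)$. This is clear for $k|p|^2/K$ and $\mathcal N$. For $\mathcal R$ it follows from (3.3) when $\ell=1$. When $\ell\ne1$ it follows because $|D|\ge cK$ uniformly on this interval. So (3.4) persists for $\alpha=1+\delta$ with $\delta$ small, and we fix such a $\delta$. ∎

**Lemma 7.** *For $(n,\alpha,k)=(6,1,4)$ and $(7,\frac34,\frac{18}5)$, we have $\mathcal M(\ell,\xi)>0$ for all $\ell\ge0$ and $\xi\in\mathbb R$.*

*Proof.* Put $q=\alpha+2h$. In both cases $(k+1)\gamma=q$.

**The mode $\ell=0$.** Here
$$\begin{aligned}\mathcal M&=\frac{k(\gamma^2+t)}{h^2+t}+\frac{\gamma^2+t}{(h+1)^2+t}-\frac{(k+1)(\gamma q+t)}{q^2+t}\\&=\frac{(k+1)q(q-\gamma)}{q^2+t}-\frac{k(h^2-\gamma^2)}{h^2+t}-\frac{(h+1)^2-\gamma^2}{(h+1)^2+t}.\end{aligned}$$
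Since $q>h+1$ and $h>\gamma$, the function $(q^2+t)\mathcal M$ increases with $t$. At $t=0$, $\mathcal M$ equals $1/9$ for $n=6$ and $27/980$ for $n=7$. So $\mathcal M>0$.

**The modes $\ell\ge1$.** Put $\beta=\alpha+h$, $m=K-\beta^2$ and $Q=|D|^2$. Then $m\ge t\geq0$, and
$$D=m-2i\beta\xi,\quad Q=m^2+4\beta^2t,\quad p\bar z=t-\alpha\gamma+2i\xi,\quad \mu=m-t+\alpha q .$$
Therefore
$$Q\mathcal R=(k+1)\big(m(t-\alpha\gamma)+4\beta t\big)+\mu m=Q+kt(m+2\alpha\beta).$$
When $Q\ne0$, this gives
$$\mathcal M=\frac{k\,\mathsf A}{KQ}+\frac{\mathsf B}{\Pi},\qquad \mathsf A=(\gamma^2+t)Q-t(m+2\alpha\beta)K,\qquad \mathsf B=\Pi(\mathcal N-1).$$

*Dimension 6.* Here $K=m+9$, $Q=m^2+36t$ and $\Pi=(m+8)^2+4t$. We find
$$\mathsf A=m^2-15mt+36t^2-18t,\qquad \mathsf B=8(m+4-2t).$$
Expanding,
$$\tfrac14KQ\Pi\,\mathcal M=144t^3+1440t+\big(c_2t^2-c_1mt+c_0m^2\big),$$
where
$$c_2=36m^2+372m+936,\quad c_1=19m^2+218m+312,\quad c_0=3m^2+42m+136 .$$
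Since $c_2\ge36(m+5)^2$ and $c_0\ge3(m+6)^2$, we have
$$2\sqrt{c_0c_2}\ge20(m+5)(m+6)>c_1 .$$
Thus $\mathcal M>0$ whenever $(m,t)\ne(0,0)$. The remaining point is $(\ell,\xi)=(1,0)$. There (3.3) gives $\mathcal M=\frac49-\frac53+\frac32=\frac5{18}$.

*Dimension 7.* Here $m>0$, $K=m+\frac{169}{16}$ and $Q=m^2+\frac{169}4t$. We find
$$16\,\mathsf A=25m^2-247mt+676t^2+\tfrac{1859}{8}t,\qquad 16\,\mathsf B=19(7m-16t)+\tfrac{3021}{16}.$$
Since $247^2<4\cdot25\cdot676$, we have $\mathsf A>0$. If $x:=t/m\le7/16$, then also $\mathsf B>0$ and we are done.

Suppose $x>7/16$. We have $\Pi/K\ge K-2=m+\frac{137}{16}$ and $Q\le m(m+\frac{169}4)$, so $KQ/\Pi\le5m$. Hence
$$\frac{16KQ}{m^2}\,\mathcal M\ge\frac{18}5(25-247x+676x^2)-95(16x-7)=\frac{12168x^2-12046x+3775}{5}.$$
This is positive because $12046^2<4\cdot12168\cdot3775$. ∎

## 4. Proof of Theorem 1

**Proposition 8.** *There is $\varepsilon=\varepsilon(n)\in(0,1)$ with the following property. Let $u\in C^2(\overline{B_1})$, and suppose that $g=-\Delta u$ is Lipschitz and*
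$$\nabla g=V\nabla u+g\,\mathbf b\quad\text{a.e. in }B_1,\qquad |\mathbf b|\le\varepsilon .$$
*Suppose also that $V\ge0$ is bounded and, extended by zero, satisfies (2.1). Then*
$$\|D^2u\|_{L^2(B_{3/4})}\le C\|\nabla u\|_{L^2(B_1)}. \tag{4.1}$$
*If $n\in\{6,7\}$ and $\tau$ is as in Section 3, then for every $y\in B_{1/4}$,*
$$\int_{B_{1/2}}\frac{g^2}{|x-y|^{2\tau}}+\frac{|\nabla u-P_y|^2}{|x-y|^{2\tau+2}}\,dx\le C\|u\|^2_{W^{2,2}(B_{3/4})}. \tag{4.2}$$
*Here $P_y=\nabla u(y)$ if $n=6$, $P_y=0$ if $n=7$, and $C=C(n)$.*

*Proof.* The constants below do not depend on $\varepsilon$.

**Proof of (4.1).** Take $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{7/8}$. Set $N=\|\chi g\|_2$ and $M=\|\nabla u\|_{L^2(B_1)}$. Integrating by parts,
$$\int\chi^2V|\nabla u|^2=\int\chi^2(\nabla g-g\mathbf b)\cdot\nabla u\le N^2+CNM\le(N+CM)^2 .$$
Moreover $\nabla(\chi g)-\chi V\nabla u=g\nabla\chi+\chi g\mathbf b$. Since $g=-\Delta u$, another integration by parts gives $\|g\nabla\chi\|_*\le CM$. Also $\|\chi g\mathbf b\|_*\le C\varepsilon N$.

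Apply Lemma 5 with $\psi=\chi g$ and $b=\chi V\nabla u$, and then Lemma 4 to $\chi|\nabla u|$. We obtain
$$N\le\sqrt{(1+\varepsilon)\tfrac{n-2}n}\,(N+CM)+CM+C\varepsilon N .$$
For small $\varepsilon$ this gives $N\le CM$. The interior $L^2$ estimate for the Laplacian then yields (4.1).

**Proof of (4.2).** Centre the polar coordinates of Section 3 at $y$. Take $\chi\in C_c^\infty(B_{3/4})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Then $r<1$ on the support of $\chi$, and $r\ge\frac14$ outside $B_{1/2}$. Set
$$w=\chi u,\quad g_w=-\Delta w,\quad N=\|r^{-\tau}g_w\|_2<\infty,\quad M=\|u\|_{W^{2,2}(B_{3/4})}.$$
Then $\nabla g_w=\chi V\nabla u+e$, where
$$e=\chi g\mathbf b+g\nabla\chi-\nabla(2\nabla\chi\cdot\nabla u+u\Delta\chi).$$
In $B_{1/2}$ we have $e=g_w\mathbf b$. Therefore
$$\|r^{-\tau}e\|_2\le\varepsilon N+CM. \tag{4.3}$$

Let $I=\int\nabla g_w\cdot S\nabla w$ and $J=\int\chi^2V\,\nabla u\cdot S\nabla u$. Lemma 4, applied to $r^{-\tau}\chi u_r$ and to $r^{-\tau}\chi|\nabla u|$, gives $E(\chi V\nabla u)^2\le(1+\varepsilon)J$. By (4.3),
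$$E(\nabla g_w)\le\sqrt{(1+\varepsilon)J}+C(\varepsilon N+M). \tag{4.4}$$
Next,
$$I-J=\int\chi u\,(\nabla g-g\mathbf b)\cdot S\nabla\chi+\int e\cdot S\nabla w .$$
The first integrand vanishes in $B_{1/2}$, so an integration by parts bounds its integral by $CM^2$. By (4.3) and (3.2), the second integral is bounded by $C(\varepsilon N+M)N$. Hence
$$J\le I+C(\varepsilon N^2+MN+M^2)\le C(N+M)^2,$$
where the last step uses (3.2). Squaring (4.4) and using (3.1), we get
$$I+cN^2\le E(\nabla g_w)^2\le I+C(\varepsilon N^2+MN+M^2).$$
For small $\varepsilon$ this gives $N\le CM$. Together with (3.2), it proves (4.2). ∎

**Proof of Theorem 1.** By first working in slightly smaller balls, we may assume $u\in C^2(\overline{B_1})$.

*Reduction to Proposition 8.* The function $g=af(u)$ satisfies $\nabla g=V\nabla u+g\nabla\log a$ with $V=af'(u)\ge0$. Let $\zeta$ be the logarithmic cutoff equal to $1$ in $B_\rho$ and $0$ outside $B_1$, so that $|\nabla\zeta|\le(|x|\log\frac1\rho)^{-1}$. By stability and Hardy's inequality, every $\phi\in C_c^\infty(\mathbb R^n)$ satisfies
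$$\int_{B_\rho}V\phi^2\le\int|\nabla(\zeta\phi)|^2\le\Big(1+\frac{2}{(n-2)\log(1/\rho)}\Big)^2\int|\nabla\phi|^2 .$$
So $x\mapsto u(\rho x)$ satisfies the hypotheses of Proposition 8 for some $\rho=\rho(n,\Lambda)$. After rescaling, the same applies in every ball contained in $B_1$.

*Part (c).* By (4.1) and a covering,
$$\|D^2u\|_{L^2(B_R(y))}\le CR^{-1}\|\nabla u\|_{L^2(B_{2R}(y))}\qquad\text{whenever }B_{2R}(y)\subset B_1 .$$
By interpolation, for every $\kappa>0$,
$$R^{2+n/2}\|D^2u\|_{L^2(B_R(y))}\le\kappa R^{2+n/2}\|D^2u\|_{L^2(B_{2R}(y))}+C_\kappa\|u\|_{L^1(B_1)} .$$
Let $Z<\infty$ be the supremum of the left side over all balls with $B_{4R}(y)\subset B_1$. For such a ball, $B_{2R}(y)$ is covered by $C(n)$ balls of radius $R/2$ centred in it, and these are admissible in the supremum. Thus $Z\le C(n)\kappa Z+C_\kappa\|u\|_{L^1}$. Choosing $\kappa$ small and covering once more, we obtain
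$$\|u\|_{W^{2,2}(B_{3/4})}\le C\|u\|_{L^1(B_1)}. \tag{4.5}$$

*Parts (a) and (b).* Let $n\in\{6,7\}$ and $y\in B_{5/8}$. Apply (4.2), with centre $0$, to $x\mapsto u(y+\rho x/8)$, and use (4.5). Since $2\tau+2=n+2\alpha-2$, we get
$$\int_{B_\sigma(y)}|\nabla u-P_y|^2\le C\sigma^{n+2\alpha-2}\|u\|^2_{L^1(B_1)}\qquad(0<\sigma\le\rho/16).$$
For $n=6$ we have $\alpha=1+\delta$, and Campanato's theorem gives (a). For $n=7$ we have $\alpha=3/4$, and Morrey's Dirichlet growth theorem gives (b). ∎

The same application of (4.2) and (4.5) gives, for $n\in\{6,7\}$ and $y\in B_{1/2}$,
$$\int_{B_{1/8}(y)}\frac{|\Delta u|^2}{|x-y|^{2\tau}}\,dx\le C\|u\|^2_{L^1(B_1)}, \tag{4.6}$$
where $2\tau=4+2\delta$ for $n=6$ and $2\tau=9/2$ for $n=7$.

## 5. Absence of touchdown

**Proof of Theorem 2(a).** Write $g=af(u)$.

For $n\le6$ we may assume $n=6$. As in [BC], we use that $F(u)$ is a subsolution. Monotonicity of $f$ gives
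$$-\Delta F(u)=af(u)^2-f'(u)|\nabla u|^2\le\Lambda g^2,\qquad 0\le F(u)\le uf(u)\le\Lambda ug .$$
By the mean value inequality, (4.5) and (4.6), for every $y\in B_{1/2}$,
$$F(u(y))\le C\int_{B_{1/8}(y)}\Big(ug+\frac{g^2}{|x-y|^4}\Big)dx\le C\|u\|_{L^1(B_1)}^2 .$$
Since $F(t)\to\infty$ as $t\uparrow1$, this bounds $u$ away from $1$.

Now let $n=7$. Suppose that $u(y)\ge1-d/2$ for some $y\in B_{1/2}$ and $d\in(0,1)$. By Theorem 1(b), applied in $B_{1/2}(y)$, we have $u\ge1-d$ in $B_\sigma(y)$, where $\sigma=c\,d^{4/3}\le1/8$. Then (4.6) gives $f(1-d)^2\sigma^7\le C\sigma^{9/2}$, that is,
$$d^{5/3}f(1-d)\le C(\Lambda).$$
By hypothesis this fails for some $d=d(f,\Lambda)$. We take $\eta=d/2$. ∎

**Proof of Theorem 2(b).** It suffices to find $d_0=d_0(f,\Lambda,\Omega)>0$ such that $u<\frac12$ wherever $\operatorname{dist}(x,\partial\Omega)<d_0$. At all other points, part (a) then applies in a ball of radius $d_0$.

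Suppose that no such $d_0$ exists. Then there are profiles $a_j$, stable solutions $u_j$, and points $x_j$ of $\{u_j\ge\frac12\}$ closest to $\partial\Omega$, with $d_j=\operatorname{dist}(x_j,\partial\Omega)\to0$. On $\Omega_j=(\Omega-x_j)/d_j$ define
$$v_j(y)=u_j(x_j+d_jy),\qquad g_j=-\Delta v_j,$$
and extend both by zero. Then $0\le g_j\le\Lambda d_j^2f(v_j)$. Kato's inequality applied to $(v_j-\epsilon)^+$, with $\epsilon\downarrow0$, gives
$$\Delta v_j+g_j\ge0\quad\text{in }\mathcal D'(\mathbb R^n). \tag{5.1}$$
We pass to subsequences without comment. The functions $\varrho_j=\operatorname{dist}(\cdot,\mathbb R^n\setminus\Omega_j)$ converge locally uniformly to a function $\varrho$ with $\varrho(0)=1$.

We claim that $g_j\to0$ in $L^1_{\rm loc}(\mathbb R^n)$. On $\{\varrho_j<1\}$ we have $v_j<\frac12$. So $g_j\to0$ locally uniformly in $\{\varrho<1\}$.

In $U=\{\varrho>0\}$, Theorem 1 shows that $v_j$ converges to some $v$, locally uniformly and weakly in $W^{2,2}_{\rm loc}$. In the open set $U\cap\{v<1\}$ we have $g_j\to0$ locally uniformly, so $\Delta v=0$ there. On $U\cap\{v=1\}$ we have $D^2v=0$ a.e., because $v\in W^{2,2}_{\rm loc}(U)$. Hence $\Delta v=0$ in $U$, and $g_j\rightharpoonup0$ there. Since $g_j\ge0$, it follows that $g_j\to0$ in $L^1_{\rm loc}(U)$. The open sets $U$ and $\{\varrho<1\}$ cover $\mathbb R^n$, which proves the claim.

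Testing (5.1) with cutoff functions shows that the measures $\Delta v_j$ have locally bounded mass. So $v_j$ converges in $L^1_{\rm loc}(\mathbb R^n)$ to an extension of $v$, which is subharmonic by (5.1) and the claim. Let $M=\operatorname{ess\,sup}v\le1$. Since $v_j(0)\ge\frac12$ and the convergence is uniform near $0$, we have $M\ge\frac12$.

Because $\Omega$ is Lipschitz, there is $\kappa>0$ such that $|B_R\setminus\Omega_j|\ge\kappa|B_R|$ for each $R\ge2$ and all large $j$. As $v_j=0$ outside $\Omega_j$,
$$\int_{B_R}(M-v)\ge\limsup_j\int_{B_R\setminus\Omega_j}(M-v)\ge\kappa M|B_R| .$$
Since $v$ is bounded and subharmonic, for almost every $y$,
$$v(y)\le\limsup_{R\to\infty}\frac1{|B_R|}\int_{B_R(y)}v=\limsup_{R\to\infty}\frac1{|B_R|}\int_{B_R}v\le(1-\kappa)M .$$
This contradicts $M\ge\frac12$. ∎

**Proof of Corollary 3.** Let $\lambda^*$ be the supremum of the $\lambda$ for which $(P_\lambda)$ has a solution in $C^2(\Omega)\cap C(\overline\Omega)$. We recall the standard construction of the minimal branch.

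Let $\psi$ solve $-\Delta\psi=a$ with zero boundary values. For small $\lambda$, the function $\lambda f(\frac12)\psi$ is a supersolution. Every solution is at least $\lambda f(0)\psi$. Hence $0<\lambda^*<\infty$. For $\lambda<\lambda^*$, monotone iteration from $0$ gives the minimal solution $u_\lambda$, which increases with $\lambda$.

This solution is stable. Otherwise $-\Delta-\lambda af'(u_\lambda)$ would have a negative first Dirichlet eigenvalue on a smooth domain $\Omega'\Subset\Omega$, with eigenfunction $\varphi>0$. Extend $\varphi$ by zero. For small $\epsilon$, the function $u_\lambda-\epsilon\varphi$ would be a nonnegative weak supersolution. The iteration would stay below it, a contradiction.

Theorem 2(b), applied with the profiles $\lambda a$, gives $u_\lambda\le1-\eta$ uniformly for $\lambda\in[\lambda^*/2,\lambda^*)$. Thus $f(u_\lambda)$ is uniformly bounded and $u_\lambda\le C\psi$. By interior elliptic estimates, $u^*\in C^2(\Omega)\cap C(\overline\Omega)$ solves $(P_{\lambda^*})$, and $u^*\le1-\eta$. ∎
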